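\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Nz}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Hz}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dom}{dom}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\title[Cartan subalgebras in uniform Roe algebras]{Cartan subalgebras in uniform Roe algebras.\\ Normal form and uniqueness}
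\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all Cartan subalgebras in the uniform Roe algebra of an arbitrary uniformly locally finite coarse space. Up to unitary conjugacy, they are obtained from the canonical one by Fourier transform along the orbits of a finite abelian group. We show that every C*-diagonal in a uniform Roe algebra, or in its stabilization, is unitarily conjugate to the canonical one. Moreover, we exhibit hyperbolic groups whose uniform Roe algebras have exactly one Cartan subalgebra up to unitary conjugacy. For $\Zz^2$ and for non-abelian free groups, in contrast, there are infinitely many.
\end{abstract}

\maketitle

\setlength{\parindent}{0cm} \setlength{\parskip}{0.25cm}

\section{Introduction}

By the work of Kumjian and Renault \cite{Kum,Ren}, a Cartan subalgebra provides a C*-algebra with coordinates, in the form of a twisted \'etale groupoid. Recall that $B\subseteq A$ is a \emph{Cartan subalgebra} if it is maximal abelian, contains an approximate unit for $A$, is the range of a faithful conditional expectation, and its normalizers generate $A$. Here $n\in A$ is a normalizer if $nBn^*\cup n^*Bn\subseteq B$. If in addition each character of $B$ extends to only one state of $A$, then $B$ is a \emph{C*-diagonal}. When are such coordinates determined by the algebra? For many II$_1$-factors they are, in the strongest sense: any two Cartan subalgebras are unitarily conjugate \cite{OP}. For C*-algebras, uniqueness up to automorphisms is known in some subhomogeneous cases \cite{LR,BR}, but Li and Renault showed that it fails for large classes of simple algebras \cite[\S~5]{LR}.

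Li and Renault also found a weaker form of uniqueness in Roe algebras \cite[Theorem~6.2]{LR}, based on \cite{SW,Why}. If two finitely generated exact groups have isomorphic stable uniform Roe algebras, then some isomorphism preserves the canonical Cartan subalgebras. If the groups are also non-amenable, the same is true of the uniform Roe algebras themselves.

Much more is known today. For uniformly locally finite metric spaces, stable isomorphism of uniform Roe algebras implies coarse equivalence \cite{BBFKVW} (see also \cite{MV}). Isomorphism implies bijective coarse equivalence, by Vignati \cite{Vig} for metric spaces and by Zhang \cite{Zha} for all uniformly locally finite coarse spaces. For a metric space $X$, Vignati also proves that a Cartan subalgebra $B\subseteq C^*_u(X)$ is unitarily conjugate to $\ell^\infty(X)$ provided that $B\cong\ell^\infty(\Nz)$ and that $C^*_u(X)$ is countably generated over $B$. Under property~A, this is due to White and Willett \cite{WW} (see also \cite{BFV}). These uniqueness theorems concern subalgebras which are known beforehand to be isomorphic to the canonical one. An example in \cite[\S~3]{WW} shows that there can be others.

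In this paper we assume nothing about the Cartan subalgebra, and nothing about the coarse space beyond uniform local finiteness. The results are arranged as follows.

The second section attaches an orthonormal basis to a Cartan subalgebra and gives a criterion for unitary conjugacy. It uses two ideas from \cite{Zha}: a fourth moment estimate for random diagonal operators, and the verification of Hall's marriage condition by means of an invertible approximant. Hall's theorem already appears in this context in \cite{WW}. We combine these ideas with the paving theorem of Marcus, Spielman and Srivastava \cite{MSS}.

The third section shows that the isotropy of every Cartan subalgebra is finite and abelian. We deduce that \emph{$C^*_u(X)$ and $C^*_u(X)\otimes\cK$ have exactly one C*-diagonal up to unitary conjugacy} (Theorem~\ref{thm:diag}). This contains the rigidity theorems for isomorphisms quoted above, and it extends the stable one to non-metrizable spaces.

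The fourth section gives \emph{the list of all Cartan subalgebras of $C^*_u(X)$} (Theorem~\ref{thm:all}). They come from certain actions of finite abelian groups on $X$, which we call foldings. The example of White and Willett is the model for the construction. It follows that $C^*_u(X)$ has a unique Cartan subalgebra if and only if every folding of $X$ has uniformly bounded orbits.

The last two sections show that both cases occur for finitely generated groups. Uniqueness fails for $\Zz^d$ and for free groups (Proposition~\ref{prop:many}). But \emph{there are non-elementary hyperbolic groups $\Gamma$ such that every Cartan subalgebra of $C(\beta\Gamma)\rtimes_r\Gamma$ is unitarily conjugate to $C(\beta\Gamma)$}, and likewise after stabilization (Theorem~\ref{thm:unique}). The same holds for the metric space $\Nz$. We know of no earlier example of a C*-algebra which is not of type~I and has exactly one Cartan subalgebra, even up to automorphisms.

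\section{Orthonormal bases attached to Cartan subalgebras}

A subset of a product $I\times J$ is \emph{thin} if its rows and columns have bounded cardinality. Equivalently, it is a finite union of graphs $\{(t(j),j)\}$ of partial bijections $t$. A bounded matrix is \emph{thin} if its support is thin, and \emph{monomial} if its support is the graph of one partial bijection.

To treat the unital and the stable case together, we use the following convention. A \emph{coarse space} is a set $X$ with a family of thin subsets of $X\times X$, called entourages. This family is to contain each $\{(x,x)\}$ and to be closed under subsets, finite unions, inverses and compositions. We call $Z\subseteq X$ \emph{small} if its diagonal is an entourage, and we require that the small sets have a cofinal sequence. If $X$ itself is small, we say that $X$ is \emph{unital}. The unital coarse spaces are exactly the usual uniformly locally finite coarse spaces.

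Let $A=C^*_u(X)$ be the norm closure of the set of bounded operators on $\ell^2X$ whose support is an entourage. For $a\in A$ and $\ve>0$,
\begin{equation}\label{eq:ent}
 \{(x,y):\abs{\ip{a\delta_y,\delta_x}}\geq\ve\}\ \text{ is an entourage.}
\end{equation}
The projections $p_Z$ onto $\ell^2Z$, for small $Z$, form an approximate unit. The canonical C*-diagonal is $D(X)=A\cap\ell^\infty(X)$. For unital $X$, we equip $X\times\Nz$ with the entourages contained in some $E\times\{0,\dotsc,k\}^2$, where $E$ is an entourage of $X$. Then $C^*_u(X\times\Nz)$ is the stable uniform Roe algebra $C^*_s(X)=C^*_u(X)\otimes\cK$, and $D(X\times\Nz)=\ell^\infty(X)\otimes c_0$. Unitary conjugacy always refers to unitaries in the multiplier algebra of $A$.

Let $\xi=(\xi_s)_{s\in S}$ be an orthonormal basis of $\ell^2X$. For $T\subseteq S$, let $q_T$ be the projection onto the closed span of $\{\xi_s:s\in T\}$, and let $\ell^\infty_\xi(T)$ be the algebra of $\xi$-diagonal operators supported on $T$. We call $T$ \emph{small} if $\inf_Z\norm{(1-p_Z)q_T}=0$, where $Z$ runs through the small subsets of $X$.

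\begin{definition}
The basis $\xi$ is \emph{adapted} if the $\xi$-matrix of every $a\in A$ is a norm limit of thin matrices, and $\inf_{T\text{ small}}\norm{p_Z(1-q_T)}=0$ for every small $Z\subseteq X$.
\end{definition}

In this case $q_Ta\to a$ for all $a\in A$ as the small set $T$ increases. Moreover, the sets $\{s:\norm{p_Z\xi_s}\geq\frac12\}$, for small $Z$, are small and cofinal among the small subsets of $S$. If $X$ is unital, then all sets are small.

The first lemma is essentially contained in \cite{WW}.

\begin{lemma}\label{lem:basis}
Let $B\subseteq A$ be a Cartan subalgebra with faithful conditional expectation $P$. There is an adapted basis $\xi$ such that $B=A\cap\ell^\infty_\xi(S)$ and $q_{\{s\}}\in B$ for all $s$. The map $P$ takes the diagonal part with respect to $\xi$, and the normalizers of $B$ are the elements of $A$ with monomial $\xi$-matrix. The sets $\{s:\abs{b(s)}\geq\ve\}$, for $b\in B$ and $\ve>0$, are small and cofinal among the small sets.
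\end{lemma}
\begin{proof}
Let $C\subseteq X$ be a class of the equivalence relation formed by the union of all entourages. Then $\ell^2C$ is $A$-invariant and $\cK(\ell^2C)\subseteq A$. For a character $\chi$ of $B$, the restriction of $\chi\circ P$ to $\cK(\ell^2C)$ is given by a positive trace class operator $d_\chi$. Since $P$ is a bimodule map, $bd_\chi=\chi(b)d_\chi$ for $b\in B$. Since $P$ is faithful, the ranges of the $d_\chi$ span a dense subspace of $\ell^2C$. So each $\ell^2C$ has an orthonormal basis of joint eigenvectors for $B$. Let $\xi$ be the union of these bases.

Maximality of $B$ gives $B=A\cap\ell^\infty_\xi(S)$, and in particular $e_s:=q_{\{s\}}\in B$. Hence $P(a)e_s=P(e_sae_s)=\ip{a\xi_s,\xi_s}e_s$. If $n$ is a normalizer, then $ne_sn^*$ and $n^*e_sn$ are diagonal of rank at most one, so $n$ is monomial. The converse is clear. Thus $A$ is the closed span of its monomial elements.

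If $T=\{\abs b\geq\ve\}$, then $q_T\in b\,\ell^\infty_\xi(S)$, so $T$ is small. Every small subset of $S$ lies in some $\{P(p_Z)\geq\frac14\}$. Finally, given a small $Z$, choose $b\in B$ with $\norm{p_Z(1-b)}\leq\ve$. Then $\norm{p_Z(1-q_T)}\leq2\ve$ for $T=\{\abs b\geq\ve\}$.
\end{proof}

\subsection{Large coefficients}

The next lemma is a variant of the argument in \cite[\S~4]{Zha}. We need it for positive operators which are not projections, because $\ell^\infty_\xi(S)$ need not lie in $A$.

\begin{lemma}\label{lem:random}
Let $\xi$ be adapted. Let $(a_i)$ be positive operators with $\sum_ia_i\leq1$ such that the strong sum $\sum_i\pm a_i$ lies in $A$ for all choices of signs. Let $(s_k)$ be a sequence in $S$ and set $m_k(t)=\sum_i\abs{\ip{a_i\xi_{s_k},\xi_t}}^2$. If $\sup_tm_k(t)\to0$, then $\inf_k\sum_i\norm{a_i\xi_{s_k}}^2=0$.
\end{lemma}
\begin{proof}
Passing to a subsequence, we may assume that $\sum_k\sup_tm_k(t)<\infty$. Only countably many $i$ and $t$ contribute. Choose the signs independently at random, and set $a=\sum_i\pm a_i$ and $\zeta_k=a\xi_{s_k}$. Then $\norm{\zeta_k}\leq1$ and $\mathbb E\norm{\zeta_k}^2=\sum_i\norm{a_i\xi_{s_k}}^2=\sum_tm_k(t)$. The inequality $\mathbb E\abs{\sum\pm z_i}^4\leq3(\sum\abs{z_i}^2)^2$ gives
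\[
 \mathbb E\sum_t\abs{\ip{\zeta_k,\xi_t}}^4\leq3\sum_tm_k(t)^2\leq3\sup_tm_k(t).
\]
So almost surely $\sup_t\abs{\ip{\zeta_k,\xi_t}}\to0$. In that event, $\ip{c\xi_{s_k},\zeta_k}\to0$ for every operator $c$ with thin $\xi$-matrix, and hence for every $c\in A$. Taking $c=a$, we get $\norm{\zeta_k}\to0$ almost surely. Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{lem:large}
\textup{(a)} If $\xi$ is adapted and $T\subseteq S$ is small, then there are a small $Z\subseteq X$ and $\kappa>0$ with $\max_{x\in Z}\abs{\xi_s(x)}>\kappa$ for all $s\in T$.

\textup{(b)} If $\xi$ is as in Lemma~\ref{lem:basis} and $Z\subseteq X$ is small, then there is $\kappa>0$ with $\max_{s\in S}\abs{\xi_s(x)}>\kappa$ for all $x\in Z$.
\end{lemma}
\begin{proof}
(a) Choose a small $Z$ with $\norm{p_Z\xi_s}\geq\frac12$ for all $s\in T$. Suppose that $s_k\in T$ and $\max_{x\in Z}\abs{\xi_{s_k}(x)}\to0$. For the family $(p_{\{x\}})_{x\in Z}$ we have $m_k(t)\leq\max_{x\in Z}\abs{\xi_{s_k}(x)}^2$. Lemma~\ref{lem:random} gives $\inf_k\norm{p_Z\xi_{s_k}}=0$, a contradiction.

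(b) Choose a small $T$ with $\norm{q_T\delta_x}\geq\frac12$ for all $x\in Z$, and take $Z'$, $\kappa'$ for $T$ as in (a). Suppose that $x_k\in Z$ and $\max_s\abs{\xi_s(x_k)}\to0$. We apply Lemma~\ref{lem:random} to the basis $(\delta_x)$ and the operators $a_y=P(p_{\{y\}})$, $y\in Z'$. Their signed sums lie in $P(\ell^\infty(Z'))\subseteq A$. The matrix $(\abs{\xi_s(y)}^2)$ is doubly stochastic, hence contractive on $\ell^2$. Therefore
\[
 m_k(x)=\sum_{y\in Z'}\Big|\sum_s\abs{\xi_s(y)}^2\,\overline{\xi_s(x_k)}\,\xi_s(x)\Big|^2
 \leq\sum_s\abs{\xi_s(x_k)}^2\abs{\xi_s(x)}^2\leq\max_s\abs{\xi_s(x_k)}^2 .
\]
But $\sum_y\norm{a_y\delta_{x_k}}^2=\sum_s\abs{\xi_s(x_k)}^2\sum_{y\in Z'}\abs{\xi_s(y)}^4\geq\kappa'^4/4$, a contradiction.
\end{proof}

Note that for every $\kappa>0$, the set $\{(x,s):\abs{\xi_s(x)}>\kappa\}$ is thin, by Bessel's inequality.

\subsection{A criterion for unitary conjugacy}

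Given $T\subseteq S$ and an injective map $h:T\to X$, let $v_h$ be the partial isometry with initial projection $q_T$ and $v_h\xi_s=\delta_{h(s)}$ for $s\in T$.

We use the paving theorem in the following form. If $a$ is a bounded operator on $\ell^2T$ with diagonal part $d$, and $\ve>0$, then there is a finite partition $T=\bigsqcup T_i$ with $\norm{\sum_i1_{T_i}a1_{T_i}-d}\leq\ve$. For finite self-adjoint matrices, this is \cite[Theorem~6.1]{MSS}, with a number of pieces depending only on $\ve/\norm a$. The general case follows by compactness and by taking real and imaginary parts.

\begin{lemma}\label{lem:paving}
If $\inf_{s\in T}\abs{\xi_s(h(s))}>0$, then $v_h$ lies in the closed linear span of $\ell^\infty(h(T))\cdot\ell^\infty_\xi(T)$.
\end{lemma}
\begin{proof}
The $\xi$-diagonal part $d$ of $v_h^*q_T$ has entries $\xi_s(h(s))$, so it is invertible in $\ell^\infty_\xi(T)$. Choose a partition with $\norm{\sum_iq_{T_i}v_h^*q_{T_i}-d}\leq\ve$. Multiplying by $v_h$ on the left gives $\norm{\sum_ip_{h(T_i)}q_{T_i}-v_hd}\leq\ve$. So $v_hd$ lies in the closed span, and hence so does $v_h$.
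\end{proof}

\begin{proposition}\label{prop:conj}
Let $\xi$ be adapted, and assume that $\ell^\infty_\xi(T)\subseteq A$ for all small $T$. Then there is a bijection $g:S\to X$ such that the unitary $v_g$ is a multiplier of $A$. In particular, $A\cap\ell^\infty_\xi(S)$ is unitarily conjugate to $D(X)$.
\end{proposition}
\begin{proof}
Call a subset of $X\times S$ \emph{good} if it is a finite union of graphs of injective maps $h$ with small domain and $v_h\in A$. Subsets of good sets are good, and so is the composition of an entourage with a good set. If the graph of an injective map $h$ is good, then $v_h\in A$. The \emph{mixed support} of an operator $c$ is the set $\{(x,s):\ip{c\xi_s,\delta_x}\neq0\}$.

Let $T$ be small. By Lemmas~\ref{lem:large}(a) and~\ref{lem:paving}, $q_T$ is a finite sum $\sum_iv_{h_i}^*v_{h_i}$ with $v_{h_i}\in A$. Approximating each factor $v_{h_i}^*$ by an operator supported on an entourage, we see that $q_T$ is a norm limit of operators with good mixed support.

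Inductively, choose increasing cofinal sequences $(Z_k)_{k\geq1}$ and $(T_k)_{k\geq1}$ of small sets with
\[
 \norm{(1-p_{Z_{k+1}})q_{T_k}}<2^{-k-2},\qquad\norm{p_{Z_k}(1-q_{T_{k+1}})}<2^{-k-2}.
\]
Let $Z_k$ and $T_k$ be empty for $k\leq0$. Set $q_k=q_{T_k\setminus T_{k-1}}$ and $p_k=p_{Z_{k+1}\setminus Z_{k-2}}$. Then $\sum_k\norm{(1-p_k)q_k}<\frac12$. Choose $c_k$ with good mixed support and $\norm{c_k-q_k}<2^{-k-1}$. The strong sum $c=\sum_kp_kc_kq_k$ satisfies $\norm{1-c}<1$. Its mixed support $\Theta$ meets each $X\times T_k$ and each $Z_k\times S$ in a good set.

In particular, $\Theta$ is a locally finite bipartite graph. As $c$ and $c^*$ are injective, every finite set of vertices on either side has at least as many neighbours as elements. Hall's theorem \cite{Hal} and the Schr\"oder--Bernstein argument give a bijection $g:S\to X$ with graph in $\Theta$. Then $v_gq_{T_k}$ and $p_{Z_k}v_g$ lie in $A$. For $a\in A$, it follows that $v_ga=\lim v_gq_{T_k}a$ and $av_g=\lim ap_{Z_k}v_g$ lie in $A$.
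\end{proof}

\section{Uniqueness of C*-diagonals in Roe algebras}

Fix a Cartan subalgebra $B\subseteq A$, with $P$ and $\xi$ as in Lemma~\ref{lem:basis}. Let $u:\ell^2S\to\ell^2X$ be the unitary $\delta_s\mapsto\xi_s$.

\begin{lemma}\label{lem:u}
For small $Z$ and $T$, the operators $p_Zu$ and $u1_T$ are norm limits of thin matrices.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:large}(b), $Z$ is a finite disjoint union of ranges of maps $h$ to which Lemma~\ref{lem:paving} applies. For such $h$, the matrix $u^*v_hu$ is a limit of thin matrices, because $\ell^\infty(Z)\subseteq A$ and $\xi$ is adapted. Since $v_hu$ is monomial, $v_hv_h^*u=(v_hu)(u^*v_hu)^*$ is such a limit too. Summing over $h$ gives the claim for $p_Zu$. Finally, $u1_T=\lim_Zp_Zu1_T$.
\end{proof}

This allows us to pass to Stone--\v Cech compactifications. Partial bijections extend to the closures of their domains. A partial bijection without fixed points splits into three parts, each with disjoint domain and range. Hence, for partial bijections $t,t'$ and an ultrafilter $\omega$,
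\begin{equation}\label{eq:germ}
 t\omega=t'\omega\quad\Longleftrightarrow\quad t=t'\text{ on some member of }\omega.
\end{equation}
A thin $I\times J$-matrix $a$ therefore extends to a $\beta I\times\beta J$-matrix $\bar a$. Its entries are $\bar a(t\omega,\omega)=\lim_{j\to\omega}a(t(j),j)$, and zero at pairs which are not of this form. The map $a\mapsto\bar a$ respects sums, products and adjoints. It is contractive: $\bar a$ is a direct sum of blocks indexed by the orbits of ultrafilters under partial bijections, and every finite submatrix of a block is a limit of submatrices of $a$. So it extends to norm limits of thin matrices, with the same formula.

Let $\hat X\subseteq\beta X$ and $\hat S\subseteq\beta S$ be the unions of the closures of the small sets. We obtain a non-degenerate representation $\pi(a)=\bar a$ of $A$ on $\ell^2\hat X$. For $x,y\in\hat X$, write $x\approx y$ if $x=ty$ for a partial bijection $t$ whose graph is an entourage. Since $\pi(D(X))''=\ell^\infty(\hat X)$, the commutant
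\[
 Q:=\pi(A)'=\{f\in\ell^\infty(\hat X): f(x)=f(y)\text{ whenever }x\approx y\}
\]
is abelian.

For $\omega\in\hat S$, set $\xi_\omega=\overline{u1_T}\,\delta_\omega$, where $T\in\omega$ is small. These vectors do not depend on $T$ and are orthonormal. They form a basis of $\ell^2\hat X$, because $\inf_Z\norm{(1-p_Z)q_T}=0$ for small $T$ and $\inf_T\norm{p_Z(1-q_T)}=0$ for small $Z$. By construction, $\xi_\omega$ is supported on the points $t\omega$, where $t$ is a partial bijection from $S$ to $X$, and
\begin{equation}\label{eq:entries}
 \xi_\omega(t\omega)=\lim_{s\to\omega}\xi_s(t(s)).
\end{equation}
If a normalizer $n$ is given by $n\xi_s=c(s)\xi_{t(s)}$, then $\pi(n)\xi_\omega=c(\omega)\xi_{t\omega}$, which is read as $0$ if $c(\omega)=0$. This follows from $nu1_T=\lim_{T'}(u1_{T'})(u^*nu1_T)$.

By Lemma~\ref{lem:basis}, $B$ is a non-degenerate subalgebra of $C_0(\hat S)$. Let $\rho:\hat S\to\Spec B$ be the corresponding proper surjection. Then $B$ consists of the functions in $C_0(\hat S)$ which are constant on the fibres of $\rho$. Checking on normalizers, we find
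\begin{equation}\label{eq:state}
 \ip{\pi(a)\xi_\omega,\xi_\omega}=\chi(P(a))\quad\text{for }a\in A\text{ and }\chi=\rho(\omega).
\end{equation}
Let $V_\chi$ be the closed span of $\{\xi_\omega:\rho(\omega)=\chi\}$, which is the $\chi$-eigenspace of $\pi(B)$. Let $n$ be a normalizer. If $\chi(n^*n)=0$, then $\pi(n)$ vanishes on $V_\chi$. If $\chi(n^*n)=1$, then $\pi(n)$ maps $V_\chi$ unitarily onto $V_{\chi'}$, where $\chi'(b)=\chi(n^*bn)$, with inverse given by $\pi(n^*)$. So the unitaries of $V_\chi$ which are restrictions of such $\pi(n)$ form a group $\cH_\chi$ of monomial matrices containing $\Tz$. The \emph{isotropy group} $H_\chi=\cH_\chi/\Tz$ acts on the fibre $\rho^{-1}(\chi)$.

\begin{proposition}\label{prop:fibre}
The group $\cH_\chi$ is abelian, and $H_\chi$ is finite and acts simply transitively on $\rho^{-1}(\chi)$. For $\omega\in\rho^{-1}(\chi)$, we have $Q\xi_\omega=V_\chi$, and the function $\abs{\xi_\omega}$ on $\hat X$ depends only on $\chi$.
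\end{proposition}
\begin{proof}
By \eqref{eq:state}, $\abs{\xi_\omega(x)}^2=\inf\{\chi(P(p_Z)):Z\in x\text{ small}\}$ depends only on $\chi$. Choose $x$ where this is non-zero. Bessel's inequality then shows that the fibre is finite.

Also by \eqref{eq:state}, each element of $\cH_\chi$ has constant diagonal. So it is either a scalar or has no fixed point in the fibre. Thus $H_\chi$ acts freely. Consequently, the linear span $M$ of $\cH_\chi$ has dimension $\abs{H_\chi}$, and $\xi_\omega$ is separating for $M$.

Let $e\in\pi(B)''$ be the projection onto $V_\chi$. The normalizers span a dense subspace of $A$, so $M=e\pi(A)''e$. Hence the commutant of $M$ on $V_\chi$ is $Qe$, and $\xi_\omega$ is cyclic for it. An abelian von Neumann algebra with a cyclic vector is maximal abelian. Therefore $M=Qe$ is abelian and $\abs{H_\chi}=\dim V_\chi$, which gives transitivity.
\end{proof}

\begin{theorem}\label{thm:diag}
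For every coarse space $X$, every C*-diagonal in $C^*_u(X)$ is unitarily conjugate to $D(X)$. In particular, the uniform Roe algebra and the stable uniform Roe algebra of a uniformly locally finite coarse space each have exactly one C*-diagonal up to unitary conjugacy.
\end{theorem}
\begin{proof}
Every unit vector in $V_\chi$ defines a state of $A$ extending $\chi$. If $B$ is a C*-diagonal, these states coincide, so $\cH_\chi=\Tz$. By Proposition~\ref{prop:fibre}, $\rho$ is injective. Thus $B=C_0(\hat S)$ contains $\ell^\infty_\xi(T)$ for all small $T$, and Proposition~\ref{prop:conj} applies.
\end{proof}

\begin{corollary}
Let $X$ and $Y$ be uniformly locally finite coarse spaces. Every isomorphism $C^*_u(X)\to C^*_u(Y)$, and every isomorphism $C^*_s(X)\to C^*_s(Y)$, is unitarily equivalent to one which preserves the canonical diagonals. In the first case, $X$ and $Y$ are bijectively coarsely equivalent, which is the theorem of \cite{Zha}. In the second case, they are coarsely equivalent.
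\end{corollary}
\begin{proof}
The first assertion is immediate from Theorem~\ref{thm:diag}. A diagonal-preserving isomorphism matches the minimal projections of the diagonals, so it induces a bijection $f$ of the underlying sets. It preserves absolute values of matrix entries. By \eqref{eq:ent}, $f$ and $f^{-1}$ preserve entourages. In the stable case, the first coordinates of $x\mapsto f(x,0)$ and $y\mapsto f^{-1}(y,0)$ are then mutually inverse coarse equivalences.
\end{proof}

\section{A normal form for Cartan subalgebras in Roe algebras}

\subsection{Removing the isotropy by Fourier transform}

We keep the notation of the previous section. A \emph{chart} consists of a small set $U\subseteq S$ with $q_U\in B$, a free action of a finite abelian group $H$ on $U$, and a homomorphism $\lambda$ from $H$ to the unitary group of $q_UAq_U$, such that
\begin{itemize}
\item $\lambda_g\xi_s\in\Tz\xi_{gs}$ for all $g\in H$ and $s\in U$;
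\item every fibre of $\rho$ which meets $\overline U$ is contained in a single $H$-orbit in $\overline U$.
\end{itemize}
The last condition alone implies that all bounded $H$-invariant functions on $U$ belong to $B$. The set $\rho(\overline U)$ is compact and open, and a chart restricts to a chart on every $H$-invariant subset of $U$.

\begin{lemma}\label{lem:chart}
Let $W$ be a neighbourhood of $\chi\in\Spec B$. There is a chart with group $H=H_\chi$ and $\rho^{-1}(\chi)\subseteq\overline U\subseteq\rho^{-1}(W)$.
\end{lemma}
\begin{proof}
Since $\cH_\chi$ is abelian and $\Tz$ is divisible, the map $\cH_\chi\to H$ splits. Choose normalizers $n_g$, $g\in H$, whose restrictions to $V_\chi$ form a splitting. Write $n_g\xi_s=c_g(s)\xi_{t_g(s)}$, and fix $\omega_0\in\rho^{-1}(\chi)$. By \eqref{eq:germ}, we can choose $Y\in\omega_0$ such that $t_1=\mathrm{id}$ and $t_gt_k=t_{gk}$ on $Y$, the sets $t_k(Y)$ are pairwise disjoint, and $\abs{c_g}\geq\frac12$ on $U=\bigcup_kt_k(Y)$. Then $U$ is small, and the $t_g$ define a free action of $H$ on $U$. As $Y$ shrinks, $\overline U$ runs through a neighbourhood basis of $H\omega_0=\rho^{-1}(\chi)$. So we may assume $\overline U\subseteq\rho^{-1}(W)$.

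Next we arrange the condition on fibres. By Lemma~\ref{lem:large}(a) and \eqref{eq:entries}, there is $\kappa>0$ with $\max_x\abs{\xi_\omega(x)}>\kappa$ for all $\omega\in\overline U$. The set
\[
 \{(s',s):\abs{\xi_s(x)}>\kappa\text{ and }\abs{\xi_{s'}(x)}>\kappa\text{ for some }x\in X\}
\]
is thin, hence the union of the graphs of partial bijections $\theta_1,\dotsc,\theta_m$. If $\omega\in\overline U$ and $\rho(\omega')=\rho(\omega)$, then $\abs{\xi_{\omega'}}=\abs{\xi_\omega}$. So both functions exceed $\kappa$ at a common point, and \eqref{eq:entries} shows that $\omega'=\theta_j\omega$ for some $j$. For each $j$, the set
\[
 \{\omega\in\overline U\cap\overline{\dom\theta_j}:\ b(\theta_j\omega)=b(\omega)\text{ for all }b\in B,\ \ \theta_j\omega\notin H\omega\}
\]
is closed, by \eqref{eq:germ}, and disjoint from $\rho^{-1}(\chi)$. We shrink $Y$ so that $\overline U$ avoids these $m$ sets. Now the condition on fibres holds, and it persists under further shrinking. In particular, $q_U\in B$.

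Multiplying $n_g$ on the right by $\abs{c_g}^{-1}q_U\in B$, we may assume that the $n_g$ are unitaries in $q_UAq_U$. The diagonal unitaries $n_gn_kn_{gk}^*\in q_UB$ take the value $1$ at $\chi$. After shrinking $Y$ once more and cutting down, they are of the form $e^{i\tau(g,k)}$ with $\tau(g,k)\in q_UB$ self-adjoint of norm less than $\pi/2$. Associativity gives
\[
 \tau(g,k)+\tau(gk,l)=n_g\tau(k,l)n_g^*+\tau(g,kl),
\]
first modulo $2\pi$, and then exactly because of the norm bound. Put $b_g=\abs H^{-1}\sum_l\tau(g,l)$. Averaging over $l$ yields $\tau(g,k)=b_g+n_gb_kn_g^*-b_{gk}$. Hence $\lambda_g=e^{-ib_g}n_g$ is a homomorphism.
\end{proof}

\begin{lemma}\label{lem:partition}
There is a partition of $S$ into charts $U_i$ such that every small set meets only finitely many $U_i$.
\end{lemma}
\begin{proof}
The space $\Spec B$ is $\sigma$-compact, and it has a basis of compact open sets by Lemma~\ref{lem:chart}. So it is a disjoint union of compact open sets $W$. It suffices to partition each $\rho^{-1}(W)$ into the closures of finitely many charts.

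By Lemma~\ref{lem:chart}, the function $\chi\mapsto\abs{\rho^{-1}(\chi)}$ is upper semicontinuous. We use induction on its maximum $n$ on $W$. The set $W_n\subseteq W$ where the maximum is attained is compact. Cover $\rho^{-1}(W_n)$ by the closures $\overline{U_1},\dotsc,\overline{U_m}\subseteq\rho^{-1}(W)$ of charts whose groups $H_j$ have order $n$. The charts
\[
 U_j'=U_j\setminus H_j\cdot\big(U_j\cap(U_1\cup\dotsb\cup U_{j-1})\big)
\]
are pairwise disjoint. Given $\chi\in W_n$, let $j$ be minimal such that $\rho^{-1}(\chi)$ meets $\overline{U_j}$. This fibre has $n$ elements, so it is a full $H_j$-orbit, and thus it lies in $\overline{U_j'}$. Therefore all fibres over the compact open set $W\setminus\bigcup_j\rho(\overline{U_j'})$ have fewer than $n$ elements. This set is empty if $n=1$, and otherwise the induction hypothesis applies to it.
\end{proof}

Let a finite abelian group $F$ act on a set. For each orbit $O$, the space $\ell^2O$ has an orthonormal basis of $F$-eigenvectors. These vectors are unique up to phases and have constant modulus on $O$. We call them the \emph{Fourier vectors} of the action.

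\begin{proposition}\label{prop:normal}
There are a unitary multiplier $w$ of $A$, a partition of $X$ into small sets $X_i$ such that every small set meets only finitely many of them, and free actions of finite abelian groups $F_i$ on $X_i$, such that the vectors $w\xi_s$ are the Fourier vectors of these actions.
\end{proposition}
\begin{proof}
Take charts $(U_i,H_i,\lambda)$ as in Lemma~\ref{lem:partition}. Let $Y_i\subseteq U_i$ be a set of orbit representatives, and let $F_i$ be the dual group of $H_i$. The vectors
\[
 \eta_{y,\alpha}=\abs{H_i}^{-1/2}\sum_{g\in H_i}\overline{\alpha(g)}\,\lambda_g\xi_y\qquad(y\in Y_i,\ \alpha\in F_i)
\]
form an orthonormal basis $\eta$. On each $U_i$, it differs from $\xi$ by a block diagonal unitary with blocks of size $\abs{H_i}$. The finite sums of the $q_{U_i}$ form an approximate unit for $A$. Hence $\eta$ is adapted, and its small index sets are those contained in finitely many of the sets $Y_i\times F_i$.

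The algebra $\ell^\infty_\eta(Y_i\times F_i)$ is spanned by products of $H_i$-invariant functions on $U_i$ with spectral projections of $\lambda$. So it lies in $A$. Proposition~\ref{prop:conj} identifies $X$ with $\bigsqcup_iY_i\times F_i$ in such a way that $w:\eta_{y,\alpha}\mapsto\delta_{(y,\alpha)}$ is a multiplier. Set $X_i=Y_i\times F_i$, with $F_i$ acting by translation. The finite sums of the projections $p_{X_i}=wq_{U_i}w^*\in A$ form an approximate unit, which gives the assertions on small sets. Finally, $w\lambda_g\xi_y=\abs{H_i}^{-1/2}\sum_\alpha\alpha(g)\delta_{(y,\alpha)}$ is a Fourier vector.
\end{proof}

\subsection{Foldings}

Now let $X$ be unital, and let a finite abelian group $F$ act on $X$ by arbitrary permutations. Let $\sigma_g$, $g\in F$, be the permutation unitaries. We write $B_F$ for the algebra of those elements of $A$ which are diagonal with respect to the Fourier vectors. In other words,
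\[
 B_F=\{a\in C^*_u(X):\ a\text{ commutes with }\ell^\infty(X)^F\text{ and with all }\sigma_g\}.
\]

\begin{definition}
The action is a \emph{folding} if
\begin{enumerate}
\item[(F1)] $O\times O$ is an entourage for each single orbit $O$;
\item[(F2)] if an entourage $E$ is contained in the orbit relation, then the set $\{(gx,gy):g\in F,\ (x,y)\in E\}$ is an entourage;
\item[(F3)] every entourage is covered by finitely many entourages, each invariant under some subgroup of $F\times F$ which projects onto both factors.
\end{enumerate}
A folding is \emph{bounded} if its orbit relation is an entourage.
\end{definition}

For metric spaces, (F1) is automatic, and every action by coarse equivalences is a folding: use the diagonal subgroup in (F3).

\begin{proposition}\label{prop:folding}
$B_F$ is a Cartan subalgebra of $A$ if and only if the action is a folding.
\end{proposition}
\begin{proof}
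The diagonal part of an operator $a$ with respect to the Fourier vectors is
\begin{equation}\label{eq:P}
 P(a)=\abs F^{-1}\sum_{g\in F}\sigma_ga_0\sigma_g^*,
\end{equation}
where $a_0$ is the restriction of the matrix of $a$ to the orbit relation.

Assume that the action is a folding. By (F1), $B_F$ contains the projections onto the Fourier vectors, so it is maximal abelian. By (F2) and \eqref{eq:P}, $P$ restricts to a faithful conditional expectation $A\to B_F$. It remains to write an operator $a$ supported on an entourage $E$ as a sum of normalizers. By (F3), we may assume that $E$ is invariant under a subgroup $L\subseteq F\times F$ projecting onto both factors. The image of $E$ in $X/F\times X/F$ is thin. Splitting further, we may assume that it is the graph of a partial bijection.

The group $L$ acts on the operators supported on $E$ by $a\mapsto\sigma_ga\sigma_k^*$. So we may also assume that $a$ is an eigenvector for this action. Then $a$ and $a^*$ send each Fourier vector to zero or to an $F$-eigenvector supported on one orbit, that is, to a multiple of a Fourier vector. Hence $a$ is a normalizer.

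Conversely, assume that $B_F$ is a Cartan subalgebra. The basis $\xi$ of Lemma~\ref{lem:basis} must then consist of the Fourier vectors. We get (F1) by applying \eqref{eq:ent} to the projection onto a Fourier vector. We get (F2) by applying \eqref{eq:ent} and \eqref{eq:P} to $P(a)$, where $a$ is the $0$-$1$-matrix of $E$.

For (F3), extend the action to $\beta X$. We claim that for $x\approx y$, the set
\[
 L=\{(g,k)\in F\times F:gx\approx ky\}
\]
is a subgroup which projects onto both factors. The matrix $u$ is now thin, and it diagonalizes $\ell^\infty(X)^F$ and the $\sigma_g$. So each $\xi_\omega$ is an $F$-eigenvector whose support is a single orbit in $\beta X$. As $x\approx y$, there are a normalizer $n$ and vectors $\xi_\omega$, $\xi_{\omega'}$ with supports $Fx$, $Fy$ such that $\ip{\pi(n)\xi_\omega,\xi_{\omega'}}\neq0$. After rescaling $n$, we have
\[
 \pi(n)f\xi_\omega=f\xi_{\omega'}\quad\text{and}\quad\pi(n^*)f\xi_{\omega'}=f\xi_\omega\qquad\text{for all }f\in Q.
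\]
Thus $f\in Q$ vanishes on $Fx$ if and only if it vanishes on $Fy$. So the two orbits meet the same $\approx$-classes, and $L$ projects onto both factors.

By Proposition~\ref{prop:fibre}, the basis vectors in $V_{\rho(\omega)}$ have the form $f_j\xi_\omega$ with $f_j\in Q$. Moreover, every $f\in Q$ agrees with a linear combination of the $f_j$ on $Fx$, hence on $Fx\cup Fy$. The vector $f_j\xi_{\omega'}=\pi(n)f_j\xi_\omega$ is a non-zero multiple of a basis vector. Therefore there are characters $\alpha_j,\alpha_j'$ of $F$ with $f_j(gx)=\alpha_j(g)f_j(x)$ and $f_j(ky)=\alpha'_j(k)f_j(y)$, and we have $f_j(x)=f_j(y)\neq0$. It follows that $L=\{(g,k):\alpha_j(g)=\alpha_j'(k)\text{ for all }j\}$. This proves the claim.

It is enough to verify (F3) for an entourage which is the graph of a partial bijection $t$. Let $y\in\overline{\dom t}$ and $x=ty$, and let $L$ be as in the claim. By \eqref{eq:germ}, there is $Y\in y$ such that $\{(gt(z),kz):z\in Y,\ (g,k)\in L\}$ is an entourage. It is $L$-invariant. By compactness of $\overline{\dom t}$, finitely many such $Y$ cover $\dom t$.
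\end{proof}

For a Cartan subalgebra $B$ of $A$, let $\deg B$ be the largest cardinality of a fibre of $\rho$. This number depends only on the abstract C*-algebra $B$. Indeed, $S$ is the set of isolated points of $\Spec B$, and $\rho:\beta S\to\Spec B$ extends the inclusion. We have $\deg B=1$ if and only if $B=\ell^\infty_\xi(S)$. Since $V_\chi=Q\xi_\omega$, the number $\deg B_F$ is the largest number of $\approx$-classes which meet one $F$-orbit in $\beta X$.

\begin{theorem}\label{thm:all}
Let $X$ be a uniformly locally finite coarse space. The Cartan subalgebras of $C^*_u(X)$ are precisely the algebras $wB_Fw^*$, where $w\in C^*_u(X)$ is a unitary and $F\curvearrowright X$ is a folding. Moreover, the following are equivalent:
\begin{enumerate}
\item[(i)] every Cartan subalgebra of $C^*_u(X)$ is unitarily conjugate to $\ell^\infty(X)$;
\item[(ii)] every Cartan subalgebra of $C^*_u(X)$ is isomorphic to $\ell^\infty(X)$;
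\item[(iii)] every folding of $X$ is bounded.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $B$ be a Cartan subalgebra. As $X$ is small, the partition in Proposition~\ref{prop:normal} is finite. Let $F=\prod_iF_i$ act on $X_i$ through $F_i$. Then $B$ is unitarily conjugate to $B_F$. Proposition~\ref{prop:folding} now gives the first assertion.

A folding is bounded if and only if $A$ contains all operators which are diagonal with respect to the Fourier vectors. Indeed, these operators are supported on the orbit relation and include the $\sigma_g$. So it is bounded if and only if $\deg B_F=1$. This proves (ii) $\Rightarrow$ (iii). Together with Proposition~\ref{prop:conj}, it also proves (iii) $\Rightarrow$ (i). The implication (i) $\Rightarrow$ (ii) is trivial.
\end{proof}

\section{Non-uniqueness of Cartan subalgebras in Roe algebras}

A finitely generated group $\Gamma$ carries a left invariant word metric, and $C^*_u(\Gamma)\cong C(\beta\Gamma)\rtimes_r\Gamma$. Even for groups, Theorem~\ref{thm:diag} does not extend from C*-diagonals to all Cartan subalgebras.

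\begin{proposition}\label{prop:many}
$C^*_u(\Zz)$ has a Cartan subalgebra which is not isomorphic to $\ell^\infty(\Zz)$. If $\Gamma=\Zz^d$ with $d\geq2$, or if $\Gamma$ is a finitely generated non-abelian free group, then $C^*_u(\Gamma)$ has infinitely many pairwise non-isomorphic Cartan subalgebras.
\end{proposition}
\begin{proof}
Suppose that $F=\Zz/n$ acts by bilipschitz maps, with a sequence of free orbits in which all distances between distinct points tend to infinity. Taking an ultrafilter limit of these orbits, we see that $\deg B_F=n$. For $\Zz$, we take $n=2$ and the map $x\mapsto-x$.

For $\Zz^2$ and $n\geq3$, start with the vectors $(1,0)$, $(0,1)$, $(-1,-1)$ and repeatedly insert the sum of two neighbours. We obtain cyclically ordered vectors $v_1,\dotsc,v_n$ such that any two consecutive ones form a basis of $\Zz^2$. Consider the map which is linear on the cones between consecutive vectors and sends $v_i$ to $v_{i+1}$. It is a bilipschitz permutation of $\Zz^2$ of order $n$, with orbits $\{kv_1,\dotsc,kv_n\}$ for $k\in\Nz$. For $d>2$, take the product with the identity.

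A finitely generated non-abelian free group is quasi-isometric to $(\Zz/n)*\Zz$ for every $n\geq2$. By \cite{Why}, quasi-isometric non-amenable uniformly discrete spaces of bounded geometry are bilipschitz equivalent. Now let $\Zz/n$ act on $(\Zz/n)*\Zz$ by left translation, and consider the orbits of the elements of the factor $\Zz$.
\end{proof}

\section{Roe algebras with a unique Cartan subalgebra}

Let $X$ be the vertex set of a connected graph of bounded degree, and let $F\curvearrowright X$ be a folding. Applying (F3) to the set of edges, we find $K\geq1$ such that the Hausdorff distance between orbits satisfies
\begin{equation}\label{eq:lip}
 d_H(Fx,Fy)\leq K\,d(x,y)\qquad\text{for all }x,y\in X.
\end{equation}

\begin{lemma}\label{lem:N}
Every folding of $\Nz=\{0,1,2,\dotsc\}$ is bounded.
\end{lemma}
\begin{proof}
The function $\mu(x)=\min Fx$ is $K$-Lipschitz and unbounded, and $\mu(0)=0$. So each $x$ is within distance $K$ of some $y$ in the image of $\mu$. As $\mu(y)=y$, we get $x-\mu(x)\leq K+K^2$.
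\end{proof}

We refer to \cite{BH} for the basic facts on hyperbolic groups used below.

\begin{proposition}\label{prop:hyp}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group. Assume that no finite subset disconnects $\partial\Gamma$, and that every quasi-isometry of $\Gamma$ is at finite distance from a left translation. Then every folding of $\Gamma$ is bounded.
\end{proposition}
\begin{proof}
Let $F\curvearrowright\Gamma$ be an unbounded folding. Let $n$ be maximal such that for every $R$, some orbit contains $n$ points at mutual distances at least $R$. We call such an orbit \emph{$R$-wide}. We have $2\leq n\leq\abs F$. Choose $R_0$ such that no orbit contains $n+1$ points at mutual distances greater than $R_0$. If $R>R_0$, every point of an $R$-wide orbit is within $R_0$ of one of the $n$ given points. Hence
\begin{equation}\label{eq:gap}
 d(y,y')\leq2R_0\ \text{ or }\ d(y,y')\geq R-2R_0\quad\text{for }y,y'\text{ in an $R$-wide orbit.}
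\end{equation}
If $Fx$ is $R$-wide, then $Fy$ is $(R-2Kd(x,y))$-wide, by \eqref{eq:lip}.

\emph{Step 1. There is a constant $C$ such that for every $r$ there is $R$ with the following property. If $Fx$ is $R$-wide and $x'\in Fx$, then some $\gamma\in\Gamma$ satisfies $d(\gamma x,x')\leq C$, and $d(\gamma y,Fy)\leq C$ whenever $d(x,y)\leq r$.}

Consider any sequence of pairs $x_k'\in Fx_k$ such that $Fx_k$ is $k$-wide. By \eqref{eq:lip}, there are maps $\varphi_k:\Gamma\to\Gamma$ with $x_k'\varphi_k(w)\in F(x_kw)$ and $\abs{\varphi_k(w)}\leq K\abs w$. A subsequence converges pointwise to a map $\varphi$ with $\varphi(1)=1$.

Fix $v,w\in\Gamma$. The orbit $F(x_kw)$ contains a point within $Kd(v,w)$ of $x_k'\varphi_k(v)$. The distance from this point to $x_k'\varphi_k(w)$ is bounded independently of $k$. By \eqref{eq:gap}, it is at most $2R_0$ for large $k$. In the same way, $F(x_kw)$ contains a point within $Kd(\varphi_k(v),\varphi_k(w))$ of $x_kv$, and for large $k$ this point is within $2R_0$ of $x_kw$. Thus
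\[
 d(\varphi(v),\varphi(w))\leq Kd(v,w)+2R_0,\qquad d(v,w)\leq Kd(\varphi(v),\varphi(w))+2R_0.
\]
Furthermore, $F(x_k'v)$ contains a point $x_kw_k$ with $\abs{w_k}\leq K\abs v$, and \eqref{eq:gap} gives $d(\varphi(w_k),v)\leq2R_0$ for large $k$. So $\varphi$ is a quasi-isometry whose constants depend only on $K$ and $R_0$.

By assumption, there is $a\in\Gamma$ such that $a^{-1}\varphi$ acts trivially on $\partial\Gamma$. Every point of $\Gamma$ is uniformly close to the three sides of an ideal triangle. So the Morse lemma gives $d(\varphi(w),aw)\leq C$ for all $w$, where $C$ depends only on $\Gamma$, $K$ and $R_0$. For given $r$ and large $k$ in the subsequence, $\gamma=x_k'ax_k^{-1}$ has the required property. Hence there is no sequence of counterexamples, and Step~1 is proved.

Non-trivial conjugacy classes in $\Gamma$ are infinite. So there is $r_0$ such that each $a\neq1$ moves some point of the $r_0$-ball around $1$ by more than $2C+2R_0$; only the finitely many $a$ with $\abs a\leq2C+2R_0$ need to be considered. By conjugation, the same holds for every $r_0$-ball. Set
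\[
 \cT(y)=\{\gamma\in\Gamma:\ d(\gamma w,Fw)\leq C\text{ whenever }d(w,y)\leq r_0\}.
\]

\emph{Step 2. There is $R_1$ such that $\cT(y)\subseteq\cT(z)$ whenever $Fy$ is $R_1$-wide and $d(y,z)=1$.}

Let $\gamma\in\cT(y)$, and choose $y'\in Fy$ within $C$ of $\gamma y$. For large $R_1$, Step~1 with $r=r_0+1$ gives $\gamma'\in\cT(y)\cap\cT(z)$ with $d(\gamma'y,y')\leq C$. Let $d(w,y)\leq r_0$. There are points of $Fw$ within $C$ of $\gamma w$ and of $\gamma'w$, and their distance is at most $4C+2r_0$. For large $R_1$, \eqref{eq:gap} improves this bound to $2R_0$. So $d(\gamma w,\gamma'w)\leq2C+2R_0$ for all these $w$, and $\gamma=\gamma'$ by the choice of $r_0$.

\emph{Step 3. Continuation to the boundary.}

Let $Fx$ be $R$-wide, where $R$ is large. By Step~1, there are $\gamma_1,\dotsc,\gamma_n\in\cT(x)$ with $d(\gamma_ix,\gamma_jx)\geq R-2C$ for $i\neq j$. For $i<j$, put
\[
 W_{ij}=\{y\in\Gamma:d(\gamma_iy,\gamma_jy)<R_1+2C\},
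\]
and let $W$ be the union of these sets. Let $\Omega$ be the component of $x$ in the subgraph of the Cayley graph spanned by $\Gamma\setminus W$. If $y\notin W$ and $\cT(y)$ contains all $\gamma_i$, then $Fy$ is $R_1$-wide. Hence Step~2 and induction along paths give
\begin{equation}\label{eq:Omega}
 d(\gamma_iy,Fy)\leq C\qquad\text{for all }y\in\Omega\text{ and all }i.
\end{equation}
Let $\Phi\subseteq\partial\Gamma$ be the set of points fixed by some $\gamma_i^{-1}\gamma_j$ with $i<j$. Since $\Gamma$ is torsion-free, $\abs\Phi\leq n(n-1)$. All accumulation points of $W$ lie in $\Phi$. So each $\zeta\in\partial\Gamma\setminus\Phi$ has a neighbourhood $N_\zeta$ in $\Gamma\cup\partial\Gamma$ such that geodesics between points of $N_\zeta\cap\Gamma$ avoid $W$. Then $N_\zeta\cap\Gamma$ lies in one component of $\Gamma\setminus W$. This component is a locally constant function of $\zeta$. It is constant because $\partial\Gamma\setminus\Phi$ is connected.

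We claim that it is $\Omega$, if $R$ was chosen large enough. Fix in advance $2n^2$ geodesic rays from $1$ with distinct endpoints, and translate them to start at $x$. Any geodesic between points on two different rays passes within a fixed distance of $x$. Suppose that both of its endpoints lie in $W_{ij}$. By thinness of quadrilaterals, $\gamma_i^{-1}\gamma_j$ then moves every point of the geodesic, and hence $x$, by an amount which is bounded independently of $R$. For large $R$ this is impossible, so each $W_{ij}$ meets at most one ray. Thus some ray avoids $W$ and ends outside $\Phi$. This proves the claim.

Finally, let $\gamma\neq1$ be one of the $\gamma_i$. Choose $\zeta\in\partial\Gamma$ such that the points $\gamma^j\zeta$, $0\leq j\leq\abs F$, are distinct and lie outside $\Phi$. Let $y_k\to\zeta$. For large $k$, all $\gamma^jy_k$ lie in $\Omega$. By \eqref{eq:Omega} and \eqref{eq:lip}, $d_H(F(\gamma^{j+1}y_k),F(\gamma^jy_k))\leq KC$. So the $\abs F+1$ points $\gamma^jy_k$ lie within $\abs FKC$ of $Fy_k$, while their mutual distances tend to infinity. This contradicts $\abs{Fy_k}\leq\abs F$.
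\end{proof}

It remains to find such groups. Let $M$ be a compact connected hyperbolic $3$-manifold with non-empty totally geodesic boundary, and let $\tilde M\subseteq\Hz^3$ be its universal cover. The group $\pi_1(M)$ is hyperbolic. Its boundary is a Sierpi\'nski carpet, which no finite set disconnects. By \cite[Theorem~1.2 and \S~2]{Fri}, $\Isom(\tilde M)$ is a discrete subgroup of $\Isom(\Hz^3)$, contains $\pi_1(M)$ with finite index, and is canonically isomorphic to the quasi-isometry group of $\pi_1(M)$.

\begin{lemma}\label{lem:M}
There is such a manifold with $\Isom(\tilde M)=\pi_1(M)$.
\end{lemma}
\begin{proof}
In the $12$-dimensional Teichm\"uller space of genus $3$, let $\mathcal N$ be the set of points whose surface group $G$ is properly contained in a discrete subgroup $G'$ of $\Isom(\Hz^2)$. We recall why $\mathcal N$ is nowhere dense (compare \cite{Gre}).

The orbifold $O=\Hz^2/G'$ has Euler characteristic $e(O)\geq-2$. If it has $k$ cone points, $l$ corner reflectors and underlying surface $\abs O$, then $e(O)\leq e(\abs O)-k/2-l/4$. By \cite[\S~13.3]{Thu}, its Teichm\"uller space has dimension
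\[
 -3e(\abs O)+2k+l\leq e(\abs O)-4e(O)\leq10.
\]
There are only countably many topological types of coverings, so $\mathcal N$ has measure zero.

To see that $\mathcal N$ is closed, let $G_i\to G$ with $G_i\subsetneq G_i'$. Areas of hyperbolic orbifolds are bounded below, so the indices are bounded, say by $m$. Every element of $G_i'$ has a power in $G_i$ with exponent between $1$ and $m$. Hence there is a neighbourhood of the identity which meets every $G_i'$ trivially. By cocompactness, we can choose $a_i\in G_i'\setminus G_i$ in a fixed compact set, and we may assume $a_i\to a$. Uniform discreteness shows that $a\notin G$ and that $\langle G,a\rangle$ is discrete.

Fujii and Soma \cite{FS} proved that the hyperbolic surfaces of a given genus which occur as the entire totally geodesic boundary of a compact connected hyperbolic $3$-manifold are dense in moduli space. So we can choose $M$ such that $\partial M$ is connected, of genus $3$, and not in $\mathcal N$. Then $\pi_1(M)$ acts transitively on the boundary planes of $\tilde M$. The stabilizer in $\Isom(\tilde M)$ of such a plane preserves its sides, so it acts faithfully on the plane, as a discrete group containing $\pi_1(\partial M)$. It therefore equals $\pi_1(\partial M)$. Hence $\Isom(\tilde M)=\pi_1(M)$.
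\end{proof}

\begin{theorem}\label{thm:unique}
Let $X=\Nz$, or let $X$ be a group as in Proposition~\ref{prop:hyp}, for instance the fundamental group of a manifold from Lemma~\ref{lem:M}. Then $C^*_u(X)$ and $C^*_s(X)$ each have exactly one Cartan subalgebra up to unitary conjugacy.
\end{theorem}
\begin{proof}
For $C^*_u(X)$, combine Theorem~\ref{thm:all} with Lemma~\ref{lem:N} or Proposition~\ref{prop:hyp}.

Let $B$ be a Cartan subalgebra of $C^*_s(X)=C^*_u(X\times\Nz)$, with basis $\xi$. By Proposition~\ref{prop:normal}, we may assume that $p_{Z_k}\in B$ for a cofinal sequence of small sets $Z_k\supseteq X\times\{0\}$. Write $p_{Z_k}=q_{T_k}$. The $T_k$ are cofinal among the small subsets of $S$, and $p_{Z_k}B$ is a Cartan subalgebra of $C^*_u(Z_k)$. The space $Z_k$ is bilipschitz equivalent to $X$. For $X=\Nz$, this is seen by enumerating $Z_k$ lexicographically, and in the group case it follows from \cite{Why}. By the first part, $\deg(p_{Z_k}B)=1$, which means that $\ell^\infty_\xi(T_k)\subseteq B$. Now apply Proposition~\ref{prop:conj}.
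\end{proof}

\begin{corollary}
Let $M$ be a compact connected hyperbolic $3$-manifold with non-empty totally geodesic boundary. Then $C^*_u(\pi_1(M))$ has a unique Cartan subalgebra up to unitary conjugacy if and only if $\Isom(\tilde M)$ is torsion-free.
\end{corollary}
\begin{proof}
By \cite{Why}, we may replace $\pi_1(M)$ by $\Lambda=\Isom(\tilde M)$. If $\Lambda$ is torsion-free, it satisfies the hypotheses of Proposition~\ref{prop:hyp}. Otherwise, take an element of finite order greater than one. It acts non-trivially on the limit set, which lies in no round circle. So the left translations by its powers form an unbounded folding.
\end{proof}

Theorem~\ref{thm:all} lists all Cartan subalgebras and decides the uniqueness problem. However, the only invariant we have used to tell non-canonical Cartan subalgebras apart is the degree, and we leave the following open.

\begin{question}
When do two unbounded foldings give unitarily conjugate Cartan subalgebras?
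\end{question}

\end{document}
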